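\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemme}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\CQFD}{\hfill $\square$}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}

\begin{document}

\title{Maximal functions, smoothness of norms and the Stein--Str\"omberg bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $c(K)$ be the weak type $(1,1)$ constant of the centered maximal operator
$$M_Kf(x)=\sup_{r>0}\frac{1}{|rK|}\int_{x+rK}|f(y)|\,dy,$$
where $K$ is the unit ball of a norm on $\bbR^n$. Stein and Str\"omberg proved in 1983 that $c(K)\leq Cn\log n$, and better bounds were known only for Euclidean norms. We show that $c(K)$ is at most $\sqrt n$, up to logarithmic factors, for all $2$-uniformly smooth norms and for all subspaces of $L_p$, $1\leq p<\infty$. The same bound holds for an arbitrary norm after a small perturbation: for every $K$ and $\varepsilon\in(0,1/2]$, some symmetric convex body $K'$ with $(1-\varepsilon)K\subset K'\subset(1+2\varepsilon)K$ satisfies $c(K')\leq C\varepsilon^{-1}\sqrt n(\log n)^7$. These results follow from one estimate of $c(K)$ by an averaged modulus of smoothness. Its proof follows the maximal function along lines and uses neither semigroups nor the Fourier transform.
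\end{abstract}

\section{Introduction}
This paper is about the growth with the dimension of the constant in the Hardy--Littlewood maximal inequality. Let $K\subset\bbR^n$ be an origin-symmetric convex body, with associated norm $\|\cdot\|$, and let
$$M_Kf(x)=\sup_{r>0}\frac{1}{|rK|}\int_{x+rK}|f(y)|\,dy,\quad x\in\bbR^n.$$
We denote by $c(K)$ the least constant such that
$$\lambda\,|\{M_Kf>\lambda\}|\leq c(K)\|f\|_1\quad\mbox{for all } f\in L^1(\bbR^n),\ \lambda>0.$$
Vitali's covering lemma gives $c(K)\leq 3^n$. Stein and Str\"omberg \cite{SS} proved that
\begin{equation}\label{eq:SS}
c(K)\leq Cn\log n
\end{equation}
for every $K$. It is a long-standing problem to decide for which norms, and by how much, \eqref{eq:SS} can be improved; see \cite{NT,DGM}.

Two bodies have received most of the attention. One is the Euclidean ball, for which Stein and Str\"omberg obtained the bound $Cn$. Very recently, Spector and Stockdale \cite{SpSt} lowered it to $C\sqrt n\log n$. Both proofs compare ball averages with the heat semigroup, and this comparison has no known counterpart for other norms.

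The other is the cube. Aldaz \cite{Al} proved that its constant tends to infinity with $n$. Aubrun \cite{Au} gave a first rate, and Iakovlev and Str\"omberg \cite{IS} proved a lower bound of order $n^{1/4}$. No bound for general $K$ can therefore be smaller than a power of $n$.

Much more is known away from the endpoint. The $L^p$ norm of $M_K$ is bounded independently of $n$ and $K$ when $p>3/2$, by Bourgain \cite{B86} and Carbery \cite{Ca}. For $\ell_q^n$ balls and cubes this extends to all $p>1$, by M\"uller \cite{Mu} and Bourgain \cite{B14}. However, Naor and Tao \cite{NT} constructed metric measure spaces with $n$-dimensional volume growth and dimension-free $L^p$ bounds on which \eqref{eq:SS} is sharp. They concluded that an improvement should have to use the geometry of the normed space. To our knowledge, none has been published outside the Euclidean case.

We obtain such an improvement, by a power of $n$, from the smoothness of the norm. Up to powers of $\log n$, we prove the following.
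\begin{enumerate}
\item If the modulus of smoothness has power type $p\in(1,2]$, then $c(K)$ is at most of order $n^{1/p}$ (Theorem \ref{theo:smooth}).
\item If $K$ is the unit ball of a subspace of $L_p$, $1\leq p<\infty$, then $c(K)$ is at most of order $\sqrt{pn}$ (Theorem \ref{theo:Lp}).
\item Every $K$ is within a factor $1+O(\varepsilon)$ of a body $K'$ for which $c(K')$ is at most of order $\sqrt n/\varepsilon$ (Theorem \ref{theo:renorm}).
\end{enumerate}
The last statement settles the almost isometric form of the problem: after an arbitrarily small perturbation, every norm satisfies the best known Euclidean bound up to logarithms. Allowing a perturbation of the body is a point of view taken by Klartag \cite{K06} for the slicing problem. We do not improve \eqref{eq:SS} for every body without perturbation, and we do not know whether the exponent $1/2$ is optimal.

The mechanism is the following. Suppose that the ball $x+rK$ nearly realizes $M_Kf(x)$, and that $M_Kf$ is not much larger at $x-hv$. Then few of the points carrying the mass of $x+rK$ get much closer to the center when the center moves to $x-hv$. By smoothness, few of them get farther when the center moves a little in the opposite direction. So the radius $r$ remains nearly optimal there. This limits the number of essentially different optimal radii that can occur along a line.

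Section \ref{sec:2} turns this observation into a general estimate. Section \ref{sec:3} applies it to uniformly smooth spaces and to subspaces of $L_p$, and Section \ref{sec:4} constructs the perturbation of an arbitrary norm. A one-dimensional lemma is deferred to the appendix.

\section{A maximal inequality from smoothness}\label{sec:2}
Throughout, $n\geq 3$, and $C,c$ denote positive universal constants whose values may change. We write $|\cdot|$ for the Lebesgue measure of a set and for the Euclidean norm of a vector. Since $c(K)\leq 3^n$, we may assume in all proofs that $n$ is larger than a universal constant.

We call a Borel set $G\subset K$ {\it large} if $|K\setminus G|\leq |K|/n$. For such a set and $u\in K$, let
$$w(u)=\max\left\{\tau\in[0,1]\ ;\ \|u+\tau v\|+\|u-\tau v\|\leq 2+\frac2n\ \mbox{ for all } v\in G\right\}.$$
The function $\tau\mapsto\|u+\tau v\|+\|u-\tau v\|$ is even and convex, so that
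\begin{equation}\label{eq:w}
\|u+\tau v\|+\|u-\tau v\|\leq 2+\frac2n,\qquad u\in K,\ v\in G,\ |\tau|\leq w(u).
\end{equation}
The sets $\{w\geq\tau\}$ are closed, and $w\geq 1/n$ by the triangle inequality. We define
$$S(K,G)=\frac{1}{|K|}\int_K\frac{du}{w(u)}\in[1,n].$$

\begin{theo}\label{theo:main}
For every symmetric convex body $K\subset\bbR^n$ and every large set $G\subset K$,
$$c(K)\leq C(\log n)^5\,S(K,G).$$
\end{theo}
The rest of this section is devoted to the proof.

\subsection{Localization}
Let $f\geq0$ be an integrable Borel function. For $t\in\bbR$, its average at radius $e^t$ is
$$A_tf(x)=\frac{1}{|e^tK|}\int_{x+e^tK}f(y)\,dy=\frac1{|K|}\int_Kf(x-e^tu)\,du.$$
This is a continuous function of $(x,t)$. It satisfies $\|A_tf\|_1=\|f\|_1$ and
\begin{equation}\label{eq:mono}
A_{t'}f\geq e^{-n(t'-t)}A_tf,\qquad t'\geq t.
\end{equation}
Put $T=\log n$, $I=[0,T]$ and $M_If=\max_{t\in I}A_tf$. The function $M_If$ is finite and continuous.

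\begin{prop}\label{prop:level}
For all $\lambda>0$,
$$\lambda\,|\{\lambda<M_If\leq2\lambda\}|\leq C(\log n)^5S(K,G)\|f\|_1.$$
\end{prop}
{\it Proof of Theorem \ref{theo:main}:}
Summing Proposition \ref{prop:level} over the levels $2^k\lambda$, $k\geq0$, shows that the weak type $(1,1)$ norm of $M_I$ is at most $C(\log n)^5S(K,G)$. We now use the localization theorem of Naor and Tao \cite[Theorem 1.1]{NT}. It applies to any metric measure space in which $\mu(B(x,(1+\frac1n)r))\leq 5\mu(B(x,r))$ for all $x$ and $r$. It states that the centered maximal operator $M$ satisfies
$$\|M\|_{L^1\to L^{1,\infty}}\leq C+C\sup_{r>0}\|M_{[r,nr]}\|_{L^1\to L^{1,\infty}},$$
where $M_{[r,nr]}$ uses only the radii in $[r,nr]$. The hypothesis holds in $(\bbR^n,\|\cdot\|)$ since $(1+\frac1n)^n\leq e$. By dilation, all the operators $M_{[r,nr]}$ have the same norm as $M_I$.\CQFD

\subsection{A weight on nearly optimal radii}
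We fix $f$ and $\lambda$, and use the parameters
$$\beta=3\log n,\qquad \kappa=\log(32\beta),\qquad s=\frac1{2n\beta},\qquad \delta=\frac{1}{2\beta(\kappa+2)}.$$
We first discard the ends of $I$. Let $I_0=[\kappa/n,T-1/n]$ and
$$E=\{x\ ;\ \lambda<M_If(x)\leq2\lambda\ \mbox{ and }\ A_tf(x)\leq\lambda/2\ \mbox{ for all } t\in I\setminus I_0\}.$$
By \eqref{eq:mono}, a point of $\{\lambda<M_If\leq2\lambda\}\setminus E$ satisfies $A_{\kappa/n}f>e^{-\kappa}\lambda/2$ or $A_Tf>e^{-1}\lambda/2$. Markov's inequality gives
\begin{equation}\label{eq:ends}
\lambda\,|\{\lambda<M_If\leq2\lambda\}\setminus E|\leq(64\beta+2e)\|f\|_1.
\end{equation}

We bound $|E|$ by duality, in the spirit of C\'ordoba and Fefferman \cite{CF}. Instead of selecting one optimal radius at each point, we spread a weight over all the nearly optimal ones. For $x\in E$ and $t\in I$, let
$$Z(x)=\int_I\big(A_tf(x)\big)^\beta dt,\qquad \omega(x,t)=\frac{\big(A_tf(x)\big)^\beta}{Z(x)}\,1_{\{A_tf(x)>\lambda/2\}},$$
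and let $\omega(x,t)=0$ for $x\notin E$. Note that $\omega(x,t)>0$ implies $t\in I_0$.

When $\omega(x,t)>0$, the position of the mass of $f$ in the ball $x+e^tK$ is described by the probability measure
$$\nu_{x,t}(du)=\frac{f(x-e^tu)}{|K|\,A_tf(x)}\,1_K(u)\,du.$$
We single out the vectors at which $w$ is smallest with respect to this measure:
$$V(x,t)=\left\{v\in K\ ;\ \nu_{x,t}\big(\{u\ ;\ w(u)<w(v)\}\big)\leq\frac1{8\beta}\right\}.$$
We put $V(x,t)=\emptyset$ when $\omega(x,t)=0$. The condition $v\in V(x,t)$ defines a Borel set of triples $(x,t,v)$.

\begin{lemme}\label{lem:weight}
\begin{enumerate}
\item We have $\omega\leq en\beta$, and $\int_I\omega(x,t)\,dt\geq1/2$ for all $x\in E$.
\item If $\omega(x,t)>0$, then $\nu_{x,t}(V(x,t))\geq1/(8\beta)$.
\end{enumerate}
\end{lemme}
{\it Proof:}
Let $x\in E$. The maximum $m=M_If(x)>\lambda$ is attained at some $t_0\in I_0$. The interval $[t_0,t_0+1/(n\beta)]$ is contained in $I$, and by \eqref{eq:mono} we have $(A_tf(x))^\beta\geq m^\beta/e$ on it. Hence $Z(x)\geq m^\beta/(en\beta)$ and $\omega\leq en\beta$. The values of $t$ with $A_tf(x)\leq\lambda/2$ contribute to $Z(x)$ at most
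$$T2^{-\beta}m^\beta\leq en\beta T2^{-\beta}Z(x).$$
This is at most $Z(x)/2$ for large $n$, since $2^{-\beta}\leq n^{-2}$. The first point follows.

For the second point, let $q=\sup\{r\ ;\ \nu_{x,t}(w<r)\leq1/(8\beta)\}$. By left continuity, $\nu_{x,t}(w<q)\leq1/(8\beta)$, so that $V(x,t)\supset\{w\leq q\}$. Moreover $\nu_{x,t}(w\leq q)=\lim_{r\downarrow q}\nu_{x,t}(w<r)\geq1/(8\beta)$.\CQFD

\subsection{An estimate along lines}
For $z\in\bbR^n$ and $v\in K$, define
$$H(z,v)=\int_I\omega(z+e^tv,t)\,1_{\{v\in V(z+e^tv,t)\}}\,dt.$$
Lemma \ref{lem:weight} gives $H\leq en\beta T$. The main step is that the factor $n$ can be replaced by $1/w(v)$, at the cost of some logarithms.

\begin{lemme}\label{lem:line}
For all $z\in\bbR^n$ and $v\in G$, we have $H(z,v)\leq C(\log n)^4/w(v)$.
\end{lemme}
Let us deduce Proposition \ref{prop:level} before proving this lemma.

\medskip\noindent
{\it Proof of Proposition \ref{prop:level}:}
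Consider
$$\mathcal{I}=\int_I\int_{\bbR^n}\omega(x,t)\,\frac1{|K|}\int_{V(x,t)}f(x-e^tv)\,dv\,dx\,dt.$$
Where $\omega(x,t)>0$, Lemma \ref{lem:weight} gives
$$\frac1{|K|}\int_{V(x,t)}f(x-e^tv)\,dv=A_tf(x)\,\nu_{x,t}(V(x,t))\geq\frac{\lambda}{16\beta}.$$
Hence $\mathcal{I}\geq\lambda|E|/(32\beta)$. On the other hand, Tonelli's theorem and the change of variables $x=z+e^tv$ yield
$$\mathcal{I}=\int_{\bbR^n}f(z)\,\frac1{|K|}\int_KH(z,v)\,dv\,dz.$$
We use Lemma \ref{lem:line} on $G$ and the bound $H\leq en\beta T$ on $K\setminus G$. Since $G$ is large,
$$\mathcal{I}\leq\big(C(\log n)^4S(K,G)+e\beta T\big)\|f\|_1.$$
As $S(K,G)\geq1$, we obtain $\lambda|E|\leq C(\log n)^5S(K,G)\|f\|_1$. Together with \eqref{eq:ends}, this proves the proposition.\CQFD

\medskip
Lemma \ref{lem:line} rests on the next statement, which is the only place where smoothness is used.

\begin{lemme}\label{lem:transport}
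Suppose that $\omega(x,t)>0$ and $v\in G\cap V(x,t)$. Let $h\in\bbR$ satisfy $|h|\leq w(v)e^t$ and $M_If(x-hv)\leq2\lambda$. Then, for all $\theta\in[0,\delta]$,
$$\big(A_{t+s}f(x+\theta hv)\big)^\beta\geq e^{-1}\big(A_tf(x)\big)^\beta.$$
\end{lemme}
{\it Proof:}
Put $\tau=he^{-t}$, so that $|\tau|\leq w(v)$, and let
$$D=\{u\in K\ ;\ \|u-\tau v\|\leq e^{-\kappa/n}\}.$$
If $u\in D$, the point $x-e^tu$ lies in the ball of center $x-hv$ and radius $e^{t-\kappa/n}$. Since $t\in I_0$, we have $t-\kappa/n\in I$. Therefore
$$\nu_{x,t}(D)\leq\frac{e^{-\kappa}A_{t-\kappa/n}f(x-hv)}{A_tf(x)}\leq e^{-\kappa}\,\frac{2\lambda}{\lambda/2}=\frac1{8\beta}.$$
As $v\in V(x,t)$, the set $F=\{u\in K\setminus D\ ;\ w(u)\geq w(v)\}$ satisfies $\nu_{x,t}(F)\geq1-1/(4\beta)$.

Let $u\in F$. By \eqref{eq:w},
$$\|u+\tau v\|\leq2+\frac2n-e^{-\kappa/n}\leq1+\frac{\kappa+2}{n}.$$
By convexity of the norm,
$$\|u+\theta\tau v\|\leq(1-\theta)\|u\|+\theta\|u+\tau v\|\leq1+\frac{\delta(\kappa+2)}n=1+s\leq e^s.$$
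Thus $x-e^tu$ lies in the ball of center $x+\theta hv$ and radius $e^{t+s}$. Consequently
$$A_{t+s}f(x+\theta hv)\geq e^{-ns}\,\nu_{x,t}(F)\,A_tf(x)\geq e^{-1/\beta}A_tf(x),$$
where we used $ns=1/(2\beta)$ and $1-1/(4\beta)\geq e^{-1/(2\beta)}$.\CQFD

\medskip\noindent
{\it Proof of Lemma \ref{lem:line}:}
Write $x_t=z+e^tv$. Cut $I$ into at most $CT/w(v)$ intervals of length at most $\log(1+w(v))$. Let $I'$ be one of them and
$$P=\{t\in I'\ ;\ \omega(x_t,t)>0\ \mbox{ and }\ v\in V(x_t,t)\}.$$
It is enough to prove that
\begin{equation}\label{eq:window}
\int_P\omega(x_t,t)\,dt\leq C(\log n)^3.
\end{equation}
Suppose that $P$ is nonempty, and let $a$ and $b$ be the infimum and the supremum of $e^t$ over $t\in P$. Then $b-a\leq w(v)a\leq a$. The points $z+av$ and $z+bv$ are in the closure of $E$, so that by continuity
\begin{equation}\label{eq:anchors}
M_If(z+av)\leq2\lambda,\qquad M_If(z+bv)\leq2\lambda.
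\end{equation}
For $t\in P$, put $d(t)=\min(e^t-a,\,b-e^t)$. We claim that, for $t,t'\in P$,
\begin{equation}\label{eq:pair}
|e^{t'}-e^t|\leq\delta\,d(t)\quad\Longrightarrow\quad\big(A_{t+s}f(x_{t'})\big)^\beta\geq e^{-1}\big(A_tf(x_t)\big)^\beta.
\end{equation}
Indeed, take $h=e^t-a$ if $t'\geq t$, and $h=e^t-b$ if $t'<t$. Then $|h|\leq b-a\leq w(v)e^t$, and $x_t-hv$ is one of the two points in \eqref{eq:anchors}. Moreover $x_{t'}=x_t+\theta hv$ for some $\theta\in[0,\delta]$. So \eqref{eq:pair} follows from Lemma \ref{lem:transport}.

Call a Borel set $J\subset P$ {\it short} if $|e^{t'}-e^t|\leq\delta\,d(t)$ for all $t,t'\in J$. For such a set, let $Z_J=\int_J(A_tf(x_t))^\beta dt$. Since $J\subset I_0$, we have $J+s\subset I$. Hence \eqref{eq:pair} gives, for every $t'\in J$,
$$Z(x_{t'})\geq\int_J\big(A_{t+s}f(x_{t'})\big)^\beta dt\geq e^{-1}Z_J.$$
If $J$ has positive measure, then $Z_J>0$ and
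\begin{equation}\label{eq:short}
\int_J\omega(x_t,t)\,dt=\int_J\frac{(A_tf(x_t))^\beta}{Z(x_t)}\,dt\leq e.
\end{equation}
This bound is trivial if $J$ has measure zero.

It remains to cover $P$. The set $\{t\in P\ ;\ d(t)\leq a/n\}$ has measure at most $2/n$. By Lemma \ref{lem:weight}, it contributes at most $2e\beta$ to \eqref{eq:window}. The rest of $P$ is covered by the sets
$$P_i=\{t\in P\ ;\ 2^ia/n<d(t)\leq2^{i+1}a/n\},\qquad 0\leq i\leq\log_2n.$$
The numbers $e^t$, $t\in P_i$, lie in two intervals of length $2^ia/n$. Cutting each of these into $\lceil1/\delta\rceil$ equal parts shows that $P_i$ is a union of $2\lceil1/\delta\rceil$ short sets. By \eqref{eq:short},
$$\int_P\omega(x_t,t)\,dt\leq2e\beta+2e(1+\log_2n)\lceil1/\delta\rceil\leq C(\log n)^2\log\log n,$$
which proves \eqref{eq:window}.\CQFD

\section{Uniformly smooth spaces and subspaces of $L_p$}\label{sec:3}

\subsection{Uniformly smooth norms}
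Recall that the modulus of smoothness of the norm is
$$\rho_K(\tau)=\sup\left\{\frac{\|u+\tau v\|+\|u-\tau v\|}{2}-1\ ;\ \|u\|=\|v\|=1\right\}.$$

\begin{theo}\label{theo:smooth}
If $\tau\in(0,1]$ and $\rho_K(\tau)\leq1/n$, then $c(K)\leq C(\log n)^5/\tau$. In particular, if $\rho_K(\tau)\leq(B\tau)^p$ for all $\tau>0$, with $B\geq1$ and $1<p\leq2$, then
$$c(K)\leq CB\,n^{1/p}(\log n)^5.$$
\end{theo}
{\it Proof:}
By convexity, the supremum defining $\rho_K(\tau)$ does not change if $u$ and $v$ range over $K$. With $G=K$ we thus have $w\geq\tau$ and $S(K,K)\leq1/\tau$, and Theorem \ref{theo:main} applies. For the second statement, take $\tau=n^{-1/p}/B$.\CQFD

\begin{example}\label{ex:Lp}
The modulus of smoothness of $L_p$ and of the Schatten class $S_p$ is at most $(p-1)\tau^2/2$ if $2\leq p<\infty$, and at most $\tau^p/p$ if $1<p\leq2$ (see \cite{BCL}). These bounds pass to subspaces and quotients. So the unit ball of any $n$-dimensional subspace of a quotient of one of these spaces satisfies
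$$c(K)\leq C\sqrt{pn}\,(\log n)^5\quad\mbox{if } p\geq2,\qquad c(K)\leq Cn^{1/p}(\log n)^5\quad\mbox{if } p\leq2.$$
\end{example}

\begin{example}
By Pisier's theorem \cite{Pi}, every superreflexive Banach space has an equivalent norm whose modulus of smoothness is of power type. For this norm there is $\gamma<1$ such that $c(K)=O(n^\gamma)$, uniformly over the unit balls $K$ of its $n$-dimensional subspaces.
\end{example}

\subsection{Subspaces of $L_p$}
Since $S(K,G)$ is an average, Theorem \ref{theo:main} also applies to norms that are not smooth. We use this to reach the exponent $1/2$ for all subspaces of $L_p$. The case $p=1$ includes the cross-polytopes and all their central sections.

\begin{theo}\label{theo:Lp}
Let $1\leq p<\infty$. If $(\bbR^n,\|\cdot\|)$ is linearly isometric to a subspace of a real space $L_p(\mu)$, then
$$c(K)\leq C\sqrt{pn}\,(\log n)^6.$$
\end{theo}
{\it Proof:}
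By Example \ref{ex:Lp}, we may suppose $1\leq p\leq2$. We identify $y\in\bbR^n$ with its image $y(\xi)=\langle y,a(\xi)\rangle$ in $L_p(\mu)$, where $a$ is a measurable map into $\bbR^n$. After discarding the set $\{a=0\}$, we may assume that $a$ does not vanish and that $\mu$ is $\sigma$-finite. Let $Y$ be uniformly distributed on $K$. Each $Y(\xi)$ has an even log-concave density. We put $b(\xi)=(\bbE|Y(\xi)|^p)^{1/p}>0$, so that
$$\int b^p\,d\mu=\bbE\|Y\|^p\leq1.$$
For $\Lambda\geq1$, let
$$G=\left\{v\in K\ ;\ \big\|v\,1_{\{|v|>\Lambda b\}}\big\|_{L_p(\mu)}\leq\frac1{4n}\right\}.$$
Lemma \ref{lem:1d}, applied to $Y(\xi)/b(\xi)$, and Markov's inequality give $\bbP(Y\notin G)\leq C(4n)^pe^{-c\Lambda}$. We fix $\Lambda=C\log n$ so that $G$ is large.

For $u\in K$ and $\tau\in(0,1]$, let
$$D_\tau(u)=\int\left(\frac{|u+\tau\Lambda b|^p+|u-\tau\Lambda b|^p}{2}-|u|^p\right)d\mu\geq0.$$
By Lemma \ref{lem:1d} again, $\bbE D_\tau(Y)\leq C\tau^2\Lambda^2$. Let $v\in G$ and $v_1=v\,1_{\{|v|\leq\Lambda b\}}$. For real $r$, the function $h\mapsto|r+h|^p+|r-h|^p$ is nondecreasing in $|h|$. Hence, with all norms taken in $L_p(\mu)$,
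\begin{eqnarray*}
\frac{\|u+\tau v\|+\|u-\tau v\|}2&\leq&\left(\frac{\|u+\tau v_1\|^p+\|u-\tau v_1\|^p}{2}\right)^{1/p}+\frac1{4n}\\
&\leq&\big(1+D_\tau(u)\big)^{1/p}+\frac1{4n}.
\end{eqnarray*}
Thus $D_\tau(u)\leq1/(2n)$ implies $w(u)\geq\tau$, and Markov's inequality gives
$$\bbP(w(Y)<\tau)\leq Cn\Lambda^2\tau^2.$$
Finally,
$$S(K,G)=\int_0^\infty\bbP\left(w(Y)<\frac1r\right)dr\leq\Lambda\sqrt n+\int_{\Lambda\sqrt n}^\infty\frac{Cn\Lambda^2}{r^2}\,dr\leq C\sqrt n\log n,$$
and we conclude by Theorem \ref{theo:main}.\CQFD

\section{Perturbations of an arbitrary norm}\label{sec:4}
A general norm is far from every norm with a good modulus of smoothness. It is nevertheless close to a norm that is smooth at most points and in most directions, which is all that Theorem \ref{theo:main} requires.

\begin{theo}\label{theo:renorm}
For every symmetric convex body $K\subset\bbR^n$ and every $\varepsilon\in(0,1/2]$, there is a symmetric convex body $K'$ such that
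$$(1-\varepsilon)K\subset K'\subset(1+2\varepsilon)K\qquad\mbox{and}\qquad c(K')\leq\frac C\varepsilon\sqrt n\,(\log n)^7.$$
\end{theo}

If $\varepsilon\leq n^{-1/2}(\log n)^6$, we can take $K'=K$ by \eqref{eq:SS}. We assume from now on that
\begin{equation}\label{eq:eps}
\varepsilon>n^{-1/2}(\log n)^6.
\end{equation}
The statement is invariant under invertible linear maps. We may thus suppose that a random vector $Y_0$ uniformly distributed on $K$ has identity covariance matrix. Let $g$ be an independent standard Gaussian vector. We use two known results on centered log-concave vectors $X$ in $\bbR^n$ with identity covariance.
\begin{enumerate}
\item Paouris \cite{Pa}: $\bbP(|X|\geq C\sqrt n)\leq e^{-\sqrt n}$.
\item Bizeul and Klartag \cite{BK}, combined with the bound of \cite{K23} on the Kannan--Lov\'asz--Simonovits constant: $\bbE\|g\|\leq C\log n\cdot\bbE\|X\|$ for every norm on $\bbR^n$.
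\end{enumerate}
For the norm of $K$ and $X=Y_0$, the second result gives $\bbE\|g\|\leq C\log n$. The Euclidean Lipschitz constant of a norm is at most $\sqrt{\pi/2}\,\bbE\|g\|$. So by Gaussian concentration there is a universal $C_0\geq1$ such that
\begin{equation}\label{eq:sigma}
\bbP(\|\sigma g\|>\varepsilon)\leq n^{-3},\qquad\mbox{where}\quad\sigma=\frac{\varepsilon}{C_0(\log n)^{3/2}}\leq\varepsilon.
\end{equation}
Let $Y=Y_0+\sigma g$. By the first result, there is a universal $C_1\geq1$ such that
\begin{equation}\label{eq:R}
\bbP(|Y|>R)\leq2e^{-\sqrt n},\qquad\mbox{where}\quad R=C_1\sqrt n.
\end{equation}

The density of $Y$ is
$$\varphi(y)=e^{-U(y)}=\frac{\bbP(y-\sigma g\in K)}{|K|}.$$
The function $U$ is smooth and even, satisfies $U\geq\log|K|$, and is convex by Pr\'ekopa's theorem. Differentiating the convolution gives
$$\nabla^2U(y)=\sigma^{-2}\,{\rm Id}-\sigma^{-4}\,{\rm Cov}(Y_0\mid Y=y)\leq\sigma^{-2}\,{\rm Id},$$
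and hence
\begin{equation}\label{eq:taylor}
U(y+d)\leq U(y)+\langle\nabla U(y),d\rangle+\frac{|d|^2}{2\sigma^2},\qquad y,d\in\bbR^n.
\end{equation}
The body $K'$ will be a truncated level set of $\varphi$. The following lemma describes its typical points.

\begin{lemme}\label{lem:typical}
Let $\Gamma$ be the set of $y\in\bbR^n$ such that
$$\|y\|\leq1+\varepsilon,\qquad|y|\leq R,\qquad U(y)\leq\log|K|+n,\qquad\langle\nabla U(y),y\rangle\geq n/2.$$
Then $\bbP(Y\notin\Gamma)\leq n^{-2}$ for large $n$.
\end{lemme}
{\it Proof:}
The first two conditions are controlled by \eqref{eq:sigma} and \eqref{eq:R}. For the third one,
$$\bbP\big(\|Y\|\leq1+\varepsilon,\ U(Y)>\log|K|+n\big)\leq(1+\varepsilon)^ne^{-n}\leq\left(\frac3{2e}\right)^n.$$
For the last one, let $D=\{y\ ;\ |y|\leq R,\ \langle\nabla U(y),y\rangle<n/2\}$ and $\alpha=n\sigma^2/(4R^2)\leq1/4$. For $y\in D$, inequality \eqref{eq:taylor} gives
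$$U((1+\alpha)y)\leq U(y)+\frac{n\alpha}2+\frac{n\alpha}8.$$
Since $\log(1+\alpha)\geq7\alpha/8$, it follows that
$$1\geq\int_{(1+\alpha)D}\varphi(y)\,dy\geq(1+\alpha)^ne^{-5n\alpha/8}\,\bbP(Y\in D)\geq e^{n\alpha/4}\,\bbP(Y\in D).$$
By \eqref{eq:eps}, we have $n\alpha=n\sigma^2/(4C_1^2)\geq c(\log n)^9$. The sum of the four bounds is therefore at most $n^{-2}$ for large $n$.\CQFD

\medskip\noindent
{\it Proof of Theorem \ref{theo:renorm}:}
For $a>0$, the set $L_a=\{\varphi\geq a\}$ is compact, convex and symmetric. Its volume is nonincreasing in $a$, vanishes for $a>1/|K|$, and satisfies $\int_0^\infty|L_a|\,da=1$. Together with Lemma \ref{lem:typical}, this gives
$$\int_0^{1/(2|K|)}|L_a|\,da\geq\frac12,\qquad\int_0^\infty|L_a\setminus\Gamma|\,da=\bbP(Y\notin\Gamma)\leq n^{-2}.$$
So there is $a\in(0,1/(2|K|)]$ such that $L=L_a$ satisfies $|L\setminus\Gamma|\leq2n^{-2}|L|$. By \eqref{eq:sigma}, we have $\varphi\geq1/(2|K|)$ on $(1-\varepsilon)K$, hence $L\supset(1-\varepsilon)K$. We define
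$$K'=L\cap(1+2\varepsilon)K,\qquad G=L\cap\Gamma\subset K'.$$
The required inclusions hold. The set $G$ is large in $K'$, because
$$|K'\setminus G|\leq|L\setminus\Gamma|\leq4n^{-2}|G|\leq|K'|/n.$$

Denote by $\|\cdot\|'$ the norm of $K'$ and put $\tau=\sigma/(15R)$. Then $\tau\leq\varepsilon/15$, and $\tau\geq1/n$ for large $n$ by \eqref{eq:eps}. We claim that
\begin{equation}\label{eq:claim}
\|u+\tau v\|'+\|u-\tau v\|'\leq2+\frac2n,\qquad u,v\in G.
\end{equation}
Let $\ell=\langle\nabla U(u),u\rangle\geq n/2$. Since $U$ is convex and even,
$$\pm\langle\nabla U(u),v\rangle-\ell\leq U(v)-U(u)\leq n\leq2\ell.$$
Thus $\gamma=\tau\langle\nabla U(u),v\rangle/\ell$ satisfies $|\gamma|\leq3\tau$. Let
$$m_\pm=1\pm\gamma+\frac1n\in\left[\frac12,2\right],\qquad d_\pm=\frac{u\pm\tau v}{m_\pm}-u=\frac{\pm\tau v-(\pm\gamma+1/n)u}{m_\pm}.$$
We have
$$\langle\nabla U(u),d_\pm\rangle=-\frac{\ell}{nm_\pm}\leq-\frac14,\qquad|d_\pm|\leq2R\left(4\tau+\frac1n\right)\leq10R\tau=\frac{2\sigma}3.$$
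By \eqref{eq:taylor}, $U(u+d_\pm)\leq U(u)-\frac14+\frac29\leq U(u)$, so that $u+d_\pm\in L$. Moreover, since $\tau\leq\varepsilon/15$,
$$\|u+d_\pm\|\leq(1+\varepsilon)\frac{1+\tau}{1-3\tau}\leq(1+\varepsilon)(1+5\tau)\leq1+2\varepsilon.$$
Hence $u+d_\pm\in K'$, that is, $\|u\pm\tau v\|'\leq m_\pm$. Adding these two inequalities proves \eqref{eq:claim}.

By \eqref{eq:claim}, the function $w$ associated with $(K',G)$ is at least $\tau$ on $G$. It is at least $1/n$ on $K'\setminus G$. Consequently
$$S(K',G)\leq\frac1\tau+1\leq\frac C\varepsilon\sqrt n\,(\log n)^{3/2},$$
and the result follows from Theorem \ref{theo:main}.\CQFD

\begin{remark}
The perturbation may be polynomially small. With $\varepsilon=n^{-\gamma}$ and $0<\gamma<1/2$, we still get $c(K')\leq n^{1/2+\gamma+o(1)}$. This does not improve \eqref{eq:SS} for $K$ itself, because the pointwise comparison of $M_K$ with $M_{K'}$ may lose a factor exponential in $\varepsilon n$.
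\end{remark}

\appendix
\section{A one-dimensional lemma}
\begin{lemme}\label{lem:1d}
Let $1\leq p\leq2$, and let $\eta$ be a real random variable with an even log-concave density and $\bbE|\eta|^p=1$. Then, for all $\Lambda,h>0$,
$$\bbE\big[|\eta|^p1_{\{|\eta|>\Lambda\}}\big]\leq Ce^{-c\Lambda}\qquad\mbox{and}\qquad\bbE\left[\frac{|\eta+h|^p+|\eta-h|^p}2-|\eta|^p\right]\leq Ch^2.$$
\end{lemme}
{\it Proof:}
We use standard properties of log-concave laws on the line (see \cite{BGVV}, Chapter 2). The $L^1$ and $L^2$ norms of $\eta$ are comparable, so its variance lies between two universal constants. Its density is therefore bounded by a universal constant $C_2$, and $\bbP(|\eta|>r)\leq Ce^{-cr}$ for all $r>0$. The tail bound gives the first inequality.

For $p=1$, the left side of the second inequality equals $\bbE(h-|\eta|)_+\leq C_2h^2$. For $p>1$, Taylor's formula shows that it equals
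$$\frac{p(p-1)}2\int_{-h}^h(h-|r|)\,\bbE|\eta+r|^{p-2}\,dr.$$
Splitting according to whether $|\eta+r|\leq1$ or not, we get $\bbE|\eta+r|^{p-2}\leq2C_2/(p-1)+1$. The last display is thus at most $(2C_2+1)h^2$.\CQFD

\end{document}
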